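# The universal period mapping is a rough isometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nag and Sullivan showed that a circle homeomorphism $h$ acts boundedly on $H^{1/2}$ exactly when it is quasisymmetric. They also showed that the resulting period mapping of the universal Teichmüller space is an injective holomorphic immersion. We prove that the extremal dilatation of $h$ is at most $10/3$ times the squared norm of this action. Consequently the period mapping preserves all distances up to an additive error smaller than $0.602$. We identify the optimal multiplicative constant with an extremal quantity for chord diagrams and show that it is at least $9/4$.

## 1. Introduction

Let $\mathcal H=H^{1/2}(S^1,\mathbb R)/\mathbb R$, where $\|f\|^2$ is the Dirichlet integral of the harmonic extension of $f$ to the disc $\mathbb D$. For a quasisymmetric homeomorphism $h$ of $S^1$, put $V_hf=f\circ h$. Let $K(h)$ be the least maximal dilatation of a quasiconformal extension of $h$ to $\mathbb D$. The universal Teichmüller space $T(1)$ carries the distance
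$$d_T([h_1],[h_2])=\tfrac12\log K(h_1\circ h_2^{-1}).$$

Write $\mathcal H_{\mathbb C}=W_+\oplus W_-$ for the splitting into positive and negative frequencies. The universal Siegel disc $\mathcal S$ is the open unit ball of symmetric operators $W_+\to W_-$. Its Kobayashi and Carathéodory distances agree. We denote them by $d_{\mathcal S}$, normalized by $d_{\mathcal S}(0,Z)=\operatorname{artanh}\|Z\|$. The period mapping $\Pi:T(1)\to\mathcal S$ sends $[h]$ to the operator whose graph is $V_hW_+$.

The operator $\Pi[h]$ is the Grunsky operator of the univalent function representing $[h]$ ([TT, Appendix B], [LS]). The *Grunsky norm* $\kappa=\|\Pi[h]\|$ and the *Teichmüller norm* $k$ satisfy
$$\|V_h\|^2=\frac{1+\kappa}{1-\kappa},\qquad K(h)=\frac{1+k}{1-k}.\tag{1}$$
The second identity defines $k$; the first is recalled in §6.

### Previous results

Nag and Sullivan [NS, Theorems 3.1 and 7.1] proved the two theorems quoted in the abstract, with the estimate $\|V_h\|^2\le K+K^{-1}$. The sharp form of that estimate is
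$$\|V_h\|^2\le K(h).\tag{2}$$
It is the quasi-invariance of the Dirichlet integral [A], and it can be strict [Ku1]. Takhtajan and Teo [TT] showed that $\Pi$ is a holomorphic embedding. Liu and Shen [LS] give a holomorphic left inverse near its image, together with local bi-Lipschitz estimates.

The quantitative converses to (2) that I know of are of two kinds.

* **Small norms.** The Ahlfors–Weill extension [AW] gives $k\le3\kappa$; see [Ku2]. Krushkal [Kr1] gives the constant $3/(2\sqrt2)$ in place of $3$. Such bounds say nothing when $\kappa$ is near $1$.
* **All norms.** One estimates the quasisymmetry constant of $h$, as in [BA] or [NS, (44)–(45)], and then extends $h$. With Lehtinen's estimate [Le], this gives the exponential bound $K(h)\le Ce^{\pi\|V_h\|^2}$.

An exact formula for $\kappa$ is asserted in [Kr2]. That formula is incorrect, as the remark at the end of this section shows.

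### New results

A *diagram* is a finite set of oriented chords of $\overline{\mathbb D}$ with distinct endpoints. Each chord $a$ is red or blue and has a weight $w_a>0$, and chords of the same colour are disjoint. If $a$ and $b$ cross, let $\epsilon(a,b)=\pm1$ be the sign of the determinant of their directions. Otherwise let $\epsilon(a,b)=0$. Define
$$M=\big(\sqrt{w_aw_b}\,\epsilon(a,b)\big)_{a\text{ red},\ b\text{ blue}},\qquad \gamma=\sup\frac{\|\,|M|\,\|}{\|M\|}.$$
Here $|M|$ is the entrywise absolute value, the norms are Euclidean operator norms, and the supremum is over all diagrams with a crossing. Neither norm depends on the orientations.

**Theorem 1.** *Every quasisymmetric $h$ satisfies*
$$\|V_h\|^2\le K(h)\le\tfrac{10}{3}\|V_h\|^2 .$$
*More precisely,*
$$\sup_h\frac{K(h)}{\|V_h\|^2}=\limsup_{K(h)\to\infty}\frac{K(h)}{\|V_h\|^2}=\gamma^2,\qquad \frac94\le\gamma^2\le\frac{10}3 .$$

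**Theorem 2.** *For all $X,Y\in T(1)$,*
$$\max\Big\{d_T(X,Y)-\log\gamma,\ \tfrac14 d_T(X,Y)\Big\}\le d_{\mathcal S}(\Pi X,\Pi Y)\le d_T(X,Y).$$
*The additive constant $\log\gamma\in(0.405,\,0.602)$ is optimal.*

**Corollary 3.**

1. *Every point of $T(1)$ satisfies $k\le\dfrac{7+13\kappa}{13+7\kappa}$ and $1-k\le1-\kappa\le\frac{10}3(1-k)$.*
2. *The Carathéodory distance of $T(1)$ satisfies $d_T-\log\gamma\le d_C\le d_T$.*
3. *The spectral radius of $V_h$ equals $\lim_n K(h^n)^{1/(2n)}$.*

Lin and Marković [LM] list as open the question whether $d_C=d_T$ on $T(1)$, although equality is asserted in [Kr2]. We do not settle that question, and we do not determine the numerical value of $\gamma$.

The proof of Theorem 1 builds test functions from the two foliations of an extremal quadratic differential. These foliations need not be orientable, and $\gamma$ measures the resulting cancellation. We prove $\gamma^2\le10/3$ in §2 and $K(h)\le\gamma^2\|V_h\|^2$ in §3. We show that $\gamma^2$ is optimal in §4 and that $\gamma^2\ge9/4$ in §5.

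**Remark.** Theorem 1 of [Kr2] asserts that $\kappa=k(k+\alpha)/(1+\alpha k)$. Here $\alpha\in[0,1]$ is the norm of the derivative of the Grunsky operator in the normalized extremal direction. This would imply $\kappa\ge k^2$, hence $K(h)\le2\|V_h\|^2$, which our lower bound excludes.

The failure can also be seen directly. For small $t>0$, the function $z(1+tz^{-3})^{2/3}$ has extremal Beltrami coefficient $t\bar z/|z|$. Its Grunsky matrix is $\sum_{j\ge1}t^jZ_j$, where $Z_j$ is supported on the entries with $m+n=3j$, and $\alpha=\|Z_1\|=2\sqrt2/3$. The matrix $Z_1$ lives on the block $m,n\le2$, where $Z_2$ vanishes. Hence $\kappa=\alpha t+O(t^3)$, whereas the formula gives $\alpha t+t^2/9+O(t^3)$.

### Standard facts

Write $D(F)=\int|\nabla F|^2$. If $F,G\in W^{1,2}(\mathbb D)$ have traces $f,g$, then $\|f\|^2\le D(F)$. The symplectic form
$$S(f,g)=\int_{\mathbb D}dF\wedge dG$$
depends only on the traces. It is preserved by every $V_h$, and $\|f\|=\sup_{\|g\|=1}S(f,g)$; see [NS]. If $f,g$ are continuous and $g$ has bounded variation, then $S(f,g)=\int_{S^1}f\,dg$, as one sees using the Fejér means of $f$.

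A *Teichmüller map* of dilatation $K>1$ has the form $x+iy\mapsto Kx+iy$, followed by a conformal map, in the natural coordinates of a holomorphic quadratic differential $q$. We use two classical theorems; see [RS], [S2].

**(T1)** Let $E\subset S^1$ be finite, with $|E|\ge4$. Among the quasiconformal self-maps of $\overline{\mathbb D}$ agreeing with $h$ on $E$, there is one of least dilatation $K_E$. It is conformal or a Teichmüller map. In the latter case $q$ is rational, $q\,dz^2$ is real along $S^1$, and the only poles of $q$ in $\overline{\mathbb D}$ are simple poles at points of $E$.

**(T2)** A Teichmüller map of $\mathbb D$ with $\int|q|<\infty$ has least dilatation among all maps with its boundary values.

## 2. The upper bound for $\gamma$

Put $c=\sqrt{3/10}$.

**Proposition 4.** *In any diagram one can assign to the chords vectors $v_a$ of a real Hilbert space, with $|v_a|\le1$, such that*
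$$\langle v_a,v_b\rangle=c\,\epsilon(a,b)\quad\text{whenever a red chord }a\text{ crosses a blue chord }b.\tag{3}$$

This gives $\gamma\le1/c$. Indeed, for unit vectors $p,p'$, applying the norm bound for $M$ in each Hilbert space coordinate yields
$$c\sum_{a,b}|M_{ab}|\,p_ap'_b=\sum_{a,b}M_{ab}\langle p_av_a,\,p'_bv_b\rangle\le\|M\|.$$

*Proof.* We agree that reversing a chord changes the sign of its vector. A vector is called *new* if it is orthogonal to all vectors chosen before it. We may assume that the crossing graph is connected.

**Layers and gaps.** We use the layering that Gyárfás [G] used to colour circle graphs. Fix a chord $o$, and let $L_n$ be the set of chords at distance $n$ from $o$ in the crossing graph. Each layer has a single colour, and crossings occur only between consecutive layers. For $n\ge1$, the endpoints of the chords in $L_0\cup\dots\cup L_{n-1}$ cut $S^1$ into open arcs, which we call *$n$-gaps*.

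A chord of $L_n$ has its endpoints in different $n$-gaps, because it crosses a chord of $L_{n-1}$. A chord $b\in L_{n+1}$ misses the union of the chords in $L_0\cup\dots\cup L_{n-1}$. That union is connected, so both endpoints of $b$ lie in one $n$-gap $P$. It follows that $b$ crosses $a\in L_n$ exactly when an endpoint of $a$ lies in $P$ between the endpoints of $b$.

**The induction hypothesis.** A *frame* is a triple of vectors $(\lambda,\mu,\rho)$ with
$$|\mu|^2=\tfrac67,\qquad|\lambda|^2=|\rho|^2=\langle\lambda,\mu\rangle=\langle\rho,\mu\rangle=\tfrac25 .$$
We assign vectors layer by layer and maintain the following property.

> $(H_n)$ Let $P$ be an $n$-gap. Let $p_1,\dots,p_m$ be the endpoints of chords of $L_n$ in $P$, in counterclockwise order. Let $\xi_l$ be the vector of the chord at $p_l$, oriented towards $p_l$. Then there are a frame and an index $r\in\{0,\dots,m\}$ such that
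> $$\langle\xi_l,\mu\rangle=c\ \text{ for all }l,\qquad\langle\xi_l,\lambda\rangle=c\ \text{ for }l\le r,\qquad\langle\xi_l,\rho\rangle=c\ \text{ for }l>r.$$

To start, orient all chords of $L_1$ in the same direction across $o$ and give them the same unit vector $e$. Give $o$ the vector $\pm ce$ required by (3). In each $1$-gap, all the $\xi_l$ equal one vector $\xi=\pm e$. Take $\lambda=\rho=c\xi+z_1$ and $\mu=\lambda+z_2$, where $z_1,z_2$ are new and have squared lengths $1/10$ and $16/35$. This proves $(H_1)$.

**The next layer.** Assume $(H_n)$ and fix an $n$-gap $P$. The points $p_l$ cut it into $(n+1)$-gaps $P_0,\dots,P_m$. Orient each chord $b\in L_{n+1}$ with ends in $P$ from its earlier endpoint to its later one. It runs from some $P_i$ to some $P_j$ with $i<j$.

The conditions (3) between $b$ and $L_n$ read $\langle\xi_l,v_b\rangle=\pm c$ for $i<l\le j$. The sign depends only on the colour of $L_n$. We treat the sign $+$. For the other sign, negate all the vectors $v_b$ and all the frames constructed below.

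These chords do not cross one another, so they define an outerplanar graph on $\{0,\dots,m\}$. Such a graph is 3-colourable. Take three unit vectors at mutual angles $2\pi/3$ in a new plane. Using them as colours, choose $\omega_0,\dots,\omega_m$ with $\langle\omega_i,\omega_j\rangle=-\frac12$ on every edge. For $b$ running from $P_i$ to $P_j$, put $y_b=(\omega_j-\omega_i)/\sqrt5$ and
$$v_b=\begin{cases}\lambda+y_b,& j\le r,\\ \rho+y_b,& i\ge r,\\ \mu+\frac7{15}y_b,& i<r<j.\end{cases}$$
Call chords of the third kind *middle* chords. The required inner products follow from $(H_n)$. Since $|y_b|^2=3/5$, we have $|v_b|^2=1$ in the first two cases and $|v_b|^2=\frac67+\frac{49}{375}<1$ in the third.

**The next frames.** Fix $P_j$. Since the chords of $L_{n+1}$ do not cross, all their terminal points in $P_j$ precede all their initial points in $P_j$. We use this division as the new index $r$. The vector $\xi'$ attached to a terminal point is $v_b$, and that attached to an initial point is $-v_b$. Set
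$$(\lambda_0,\rho_0,\tau)=\begin{cases}(\lambda,\,-\lambda,\,\lambda-\mu),& j<r,\\ (\lambda,\,-\rho,\,0),& j=r,\\ (\rho,\,-\rho,\,\mu-\rho),& j>r.\end{cases}$$
A middle chord can start in $P_j$ only if $j<r$, and can end there only if $j>r$. The frame identities therefore give the following.

* We have $\langle\xi',\lambda_0\rangle=\frac25$ at terminal points and $\langle\xi',\rho_0\rangle=\frac25$ at initial points.
* For chords other than middle chords, $\langle\xi',\omega_j\rangle=\frac3{2\sqrt5}$ and $\langle\xi',\tau\rangle=0$.
* For middle chords, $\langle\xi',\omega_j\rangle=\frac7{15}\cdot\frac3{2\sqrt5}$ and $\langle\xi',\tau\rangle=\frac{16}{35}$.
* The vectors $\omega_j$ and $\tau$ are orthogonal to each other and to $\lambda_0,\rho_0$, and $|\tau|^2\le\frac{16}{35}$.

Hence the vector
$$\mu_0=\tfrac{2\sqrt5}3c\,\omega_j+\tfrac76c\,\tau$$
satisfies $\langle\xi',\mu_0\rangle=c$ for every $\xi'$. Moreover $|\mu_0|^2\le\frac23+\frac{14}{75}<\frac67$. Add a new vector to $\mu_0$ to obtain $\mu'$ with $|\mu'|^2=\frac67$, and put
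$$\lambda'=\tfrac7{15}\mu'+\tfrac43c\,\lambda_0,\qquad\rho'=\tfrac7{15}\mu'+\tfrac43c\,\rho_0 .$$
Then $|\lambda'|^2=\frac{14}{75}+\frac{16}{75}=\frac25$ and $\langle\lambda',\mu'\rangle=\frac25$. At terminal points, $\langle\xi',\lambda'\rangle=\frac7{15}c+\frac8{15}c=c$. The same computations apply to $\rho'$ and the initial points. This proves $(H_{n+1})$. ∎

## 3. The inequality $K(h)\le\gamma^2\|V_h\|^2$

We use polygonal approximation, as in [RS]. Let $E$ run through an increasing sequence of finite sets with dense union in $S^1$. The extremal maps in (T1) have dilatations $K_E\le K(h)$ and agree with $h$ at three fixed points. A subsequence therefore converges uniformly on $\overline{\mathbb D}$ to an extension of $h$ with dilatation at most $\sup K_E$. Thus $\sup K_E=K(h)$.

It suffices to prove $K_E\le\gamma^2\|V_h\|^2$ for a fixed $E$. Since $\gamma\ge1$ and $\|V_h\|\ge1$, we may assume $K:=K_E>1$. Let $\Phi$ be the extremal map and $q$ its differential, normalized by $\int_{\mathbb D}|q|=1$. Put
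$$\psi=h^{-1}\circ\Phi|_{S^1}.$$
This homeomorphism fixes $E$ pointwise and preserves each component of $S^1\setminus E$.

**Step 1: trajectories.** We recall the geometry of the flat metric $|q|$; compare [S1]. Let $\Sigma$ consist of $E$ and the zeros of $q$ in $\overline{\mathbb D}$. Each arc of $S^1\setminus\Sigma$ is horizontal or vertical. At a boundary point where $q$ has order $p$, the disc has angle $(p+2)\pi/2$.

Consider a Jordan domain in $\mathbb D$ bounded by finitely many horizontal and vertical segments. Its interior angles $\theta_i$ are positive multiples of $\pi/2$. Since $q$ has no interior poles, Gauss–Bonnet gives $\sum(\pi-\theta_i)\ge2\pi$. Therefore
$$\text{every such domain has at least four angles equal to }\pi/2.\tag{4}$$

In particular, no trajectory is closed, and a vertical and a horizontal trajectory meet at most once. Cover $\overline{\mathbb D}$ by finitely many flat rectangles having points of $\Sigma$ only at corners. A trajectory crosses each rectangle at most once, so it has finite length.

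Only finitely many trajectories end in $\Sigma$. The others are crosscuts of $\mathbb D$, which we call *leaves*. Vertical leaves end on horizontal boundary arcs, and vice versa. The vertical leaves form finitely many parallel families, each filling a flat rectangle $(0,x)\times[0,\ell]$. These rectangles have total area $1$. The same holds for the horizontal leaves.

Give each set of leaves its transverse length measure. Almost every point lies on one vertical and one horizontal leaf. This pair determines the point, and the two transverse parameters are local flat coordinates. Hence
$$\text{the set of intersecting pairs of leaves has product measure }1.\tag{5}$$

Suppose a vertical leaf $\alpha$ meets a horizontal leaf $\beta$. They cut the disc into four domains. Each has one right angle at the crossing and two at endpoints of the leaves. By (4), each of the four open boundary arcs contains a pole of $q$, and so a point of $E$. Consequently
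$$\psi(\partial\alpha)\text{ separates the two points of }\partial\beta.\tag{6}$$

**Step 2: a diagram.** Divide each parallel family into $n$ closed strips of equal width, and discard the first and last. A remaining strip $a$ has width $x_a$ and length $\ell_a$. Give it the weight $w_a=x_a/\ell_a$. Both $x_a$ and $w_a$ are $O(1/n)$, where implied constants may depend on $q$ but not on $n$.

Choose a leaf in the interior of each strip. For a vertical strip, join the $\psi$-images of the endpoints of this leaf by a red chord. For a horizontal strip, join the endpoints themselves by a blue chord. A generic choice makes all endpoints distinct, so we obtain a diagram.

The *end arcs* of a horizontal strip are the two arcs in which it meets $S^1$. Those of a vertical strip are the $\psi$-images of the corresponding arcs. A pair $(a,b)$, with $a$ vertical and $b$ horizontal, is *good* if its four end arcs are disjoint.

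Only $O(n)$ pairs fail to be good. Indeed, if two closed arcs meet, one contains the initial point of the other, and a point lies in at most two end arcs of each colour.

By (6), the chords of a good pair cross whenever some leaves of the two strips meet. The other pairs and the discarded strips account for product measure $O(1/n)$. So (5) gives
$$\sum_{a,b}x_ax_b|\epsilon(a,b)|\ge1-O(1/n).$$
The vectors $(\sqrt{x_a\ell_a})_a$ and $(\sqrt{x_b\ell_b})_b$ have norm at most $1$. Testing $|M|$ on them yields
$$\|\,|M|\,\|\ge1-O(1/n).\tag{7}$$

**Step 3: test functions.** For each strip $a$, let $u_a$ be the continuous function on $\overline{\mathbb D}$ that is $0$ on one side of the strip, $1$ on the other, and affine in the transverse coordinate inside it. Then $D(u_a)=1/w_a$. For vertical $a$ and horizontal $b$, put
$$f_a=u_a\circ\Phi^{-1}|_{S^1},\qquad g_b=u_b|_{S^1}.$$
The map $\Phi$ multiplies the widths of vertical strips by $K$ and preserves their lengths. Strips of the same colour have disjoint interiors. Thus, for real vectors $\phi$ and $\chi$,
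$$\Big\|\sum_a\phi_a\sqrt{w_a}\,f_a\Big\|^2\le\frac{|\phi|^2}K,\qquad\Big\|\sum_b\chi_b\sqrt{w_b}\,g_b\Big\|^2\le|\chi|^2 .$$
It follows that the matrix $\widetilde M_{ab}=\sqrt{w_aw_b}\,S(V_hf_a,g_b)$ satisfies
$$\|\widetilde M\|\le\|V_h\|/\sqrt K.\tag{8}$$

The functions $V_hf_a=u_a\circ\psi^{-1}$ and $g_b$ are monotone on their end arcs, and equal to $0$ and $1$ on the two complementary arcs. Orient each chord so that the value $1$ lies on its left. Then
$$S(V_hf_a,g_b)=\int_{S^1}V_hf_a\,dg_b$$
equals $\epsilon(a,b)$ for good pairs, and has absolute value at most $2$ for all pairs.

Hence $\widetilde M-M$ has $O(n)$ nonzero entries, each of size $O(1/n)$. Its Hilbert–Schmidt norm is $O(n^{-1/2})$. By (7) and (8),
$$1-O(1/n)\le\gamma\|M\|\le\gamma\|V_h\|/\sqrt K+O(n^{-1/2}).$$
Letting $n\to\infty$ gives $K\le\gamma^2\|V_h\|^2$. ∎

## 4. The constant $\gamma^2$ is optimal

**Proposition 5.** *For every diagram with a crossing there are quasisymmetric maps $h_t$, $t>1$, such that*
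$$K(h_t)=t^2,\qquad\limsup_{t\to\infty}\frac{\|V_{h_t}\|}t\le\frac{\|M\|}{\|\,|M|\,\|}.$$

We need a lemma that rules out concentration along the sides of a rectangle.

**Lemma 6.** *Let $R=I\times J$ be a rectangle. Suppose $F_n\rightharpoonup F$ and $G_n\rightharpoonup G$ weakly in $W^{1,2}(R)$, while $\partial_yF_n\to0$ and $\partial_xG_n\to0$ in $L^2$. Then*
$$\int_RdF_n\wedge dG_n\to\int_RdF\wedge dG.$$

*Proof.* Subtract the limits. The cross terms tend to zero by weak convergence, so we may assume $F=G=0$. We must show that $\int_R\partial_xF_n\,\partial_yG_n\to0$.

By Rellich's theorem, $F_n,G_n\to0$ in $L^2$. Extend them to $\mathbb R^2$ by reflection and a fixed cutoff. All the hypotheses persist.

Write $\langle\xi\rangle=(1+\xi^2)^{1/2}$. Hölder's inequality gives
$$\int\langle\xi\rangle^{-1/2}\langle\eta\rangle^{1/2}|\xi\widehat F_n|^2\le\Big(\int\xi^2|\widehat F_n|^2\Big)^{3/4}\Big(\int\langle\eta\rangle^2|\widehat F_n|^2\Big)^{1/4}\to0 .$$
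Thus $\partial_xF_n\to0$ in the Hilbert tensor product $H^{-1/4}(\mathbb R)\otimes H^{1/4}(\mathbb R)$. In the same way, $\partial_yG_n\to0$ in its dual $H^{1/4}(\mathbb R)\otimes H^{-1/4}(\mathbb R)$.

Multiplication by the indicator of an interval is bounded on $H^s(\mathbb R)$ for $|s|<\frac12$ [Str]. Hence multiplication by $1_I\otimes1_J$ is bounded on both spaces, and the claim follows. ∎

*Proof of Proposition 5.* Put $\Lambda=\|\,|M|\,\|$. Pass to a component of the crossing graph that realizes $\Lambda$; this does not increase $\|M\|$. Multiplying the entries of a Perron–Frobenius eigenvector by $\sqrt{w_a}$ gives numbers $x_a>0$, for chords of both colours, with
$$\ell_a:=\sum_{b\text{ crossing }a}x_b=\Lambda x_a/w_a.\tag{9}$$

**The maps.** We follow Thurston's construction [Th]. For each crossing of a red $a$ with a blue $b$, take a rectangle $R_{ab}$ of width $x_a$ and height $x_b$, oriented like the disc. Its vertical midline represents $a$, and its horizontal midline represents $b$. Glue rectangles along sides when their crossings are consecutive on a chord.

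The union of the chords is connected, so each complementary face meets $S^1$ in at most one arc. The resulting complex $X$ is therefore a closed disc, with the cell decomposition dual to the diagram. An interior vertex corresponds to a face with $2m\ge4$ sides and has cone angle $m\pi$. Each chord $a$ gives a strip of width $x_a$ and length $\ell_a$.

Let $X_t$ be $X$ with the conformal coordinate $tx+iy$ on each rectangle. With power maps as charts at the vertices, it is a compact bordered Riemann surface, which we identify with $\overline{\mathbb D}$. All interior angles are at least $2\pi$, so its flat quadratic differential is holomorphic in the interior. It is also integrable.

The identity $X_{1/t}\to X_t$ is thus a Teichmüller map of dilatation $t^2$. By (T2), its boundary map $h_t$ has $K(h_t)=t^2$.

**The norms.** In the fixed coordinates of $X$,
$$D_{X_t}(F)=\frac1t\int_X(F_x^2+t^2F_y^2),\qquad D_{X_{1/t}}(G)=\frac1t\int_X(t^2G_x^2+G_y^2).$$
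Choose smooth unit vectors $f,g\in\mathcal H$ with $S(V_{h_t}f,g)\ge\|V_{h_t}\|-1$. Extend them harmonically to $X_t$ and $X_{1/t}$ respectively, and divide by $\sqrt t$. We obtain functions $F^t,G^t$ on $X$ with
$$\int_X\big((F^t_x)^2+t^2(F^t_y)^2\big)=\int_X\big(t^2(G^t_x)^2+(G^t_y)^2\big)=1$$
and
$$\int_XdF^t\wedge dG^t\ge\frac{\|V_{h_t}\|-1}t .$$

Subtract their means, and take a sequence $t\to\infty$ realizing the upper limit in the proposition. By the Poincaré inequality on $X$, a subsequence converges weakly in $W^{1,2}$ on every rectangle. The limits $F,G$ have matching traces on glued sides, and $F_y=G_x=0$.

So on each red strip $a$, the function $F$ depends only on the transverse coordinate. Write its increment from the right side to the left side as $\sqrt{w_a}\,\phi_a$. Define $\chi_b$ in the same way from $G$ on the blue strips. By Cauchy–Schwarz and (9),
$$1\ge\int_XF_x^2\ge\sum_a\frac{\ell_a}{x_a}w_a\phi_a^2=\Lambda|\phi|^2,$$
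and likewise $\Lambda|\chi|^2\le1$. Lemma 6, applied on each rectangle, now gives
$$\limsup_{t\to\infty}\frac{\|V_{h_t}\|}t\le\int_XdF\wedge dG=\sum_{a,b}M_{ab}\phi_a\chi_b\le\frac{\|M\|}\Lambda.\qquad∎$$

## 5. The lower bound for $\gamma$

We enlarge a nearly extremal diagram and use the fact that its ratio cannot exceed $\gamma$, which is finite by §2.

**An auxiliary graph.** Fix an integer $n\ge1$ and $0<s<1$. Consider the graph on $\{0,\dots,2n\}$ with short edges $(i-1,i)$ of weight $1$ and long edges $(2j-2,2j)$ of weight $\frac12$. All edges are directed towards their larger endpoint. We use three matrices:

* $W$ is the diagonal matrix of edge weights.
* $\partial$ is the signed vertex–edge incidence matrix, restricted to the interior vertices $1,\dots,2n-1$.
* $N$ has rows indexed by edges and columns by $l\in\{1,\dots,2n\}$. Its entry $N_{(i,j),l}$ is $1$ if $i<l\le j$, and $0$ otherwise.

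Put
$$u=\frac{(1,\dots,1)^T}{\sqrt{2n}},\qquad P=\frac{W^{1/2}N}{\sqrt{2n}},\qquad Q=\frac s2\,\partial W^{1/2},\qquad\sigma=Pu.$$
Sum the identity
$$(x-y)^2+(y-z)^2+\tfrac12(x-z)^2=2x^2+4y^2+2z^2-\tfrac12(x+2y+z)^2$$
over the triangles $(2j-2,2j-1,2j)$. This gives $\partial W\partial^T\le4$, so $\|Q\|\le s$.

The vector $2nW^{1/2}\sigma$ equals $1$ on every edge. Each interior vertex has equally many incoming and outgoing edges. There are $n$ interior vertices of degree $2$ and $n-1$ of degree $4$, and $|2n\sigma|^2=4n$. Therefore
$$Q\sigma=0,\qquad\theta:=\frac{\big|\,|Q|\sigma\big|^2}{|\sigma|^2}=s^2\,\frac{5n-4}{4n}.\tag{10}$$

**Enlarging a diagram.** Take a diagram scaled so that $\|M\|=1$. Write $r=\|\,|M|\,\|$ and $B=\begin{pmatrix}0&M\\M^T&0\end{pmatrix}$. Fix $\delta>0$ and modify every chord $e$ as follows.

1. Replace $e$ by $2n$ close parallel copies of weight $w_e/(2n)$. Their terminal points divide a small arc of $S^1$ into subarcs numbered $0,\dots,2n$. These small arcs are chosen disjoint and free of other endpoints.
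2. For each edge $(i,j)$, add a chord of the opposite colour from subarc $i$ to subarc $j$, of weight $\delta^2W_{(i,j)}/w_e$. The edges do not interlace, so these chords can be drawn disjointly.
3. In each interior subarc, add a chord of the colour of $e$ surrounding all the endpoints introduced there in step 2. Give it weight $s^2w_e/(4\delta^2)$.

The result is a diagram. With suitable orientations, its symmetric matrix is
$$B'=\begin{pmatrix}B\otimes uu^T&\delta I\otimes P^T&0\\ \delta I\otimes P&0&I\otimes Q^T\\0&I\otimes Q&0\end{pmatrix}.$$
Since $P$ has nonnegative entries, $|B'|$ has the same form with $|B|,|Q|$ in place of $B,Q$.

Let $\Lambda_\delta(\beta,Q)$ be the largest eigenvalue of
$$\begin{pmatrix}\beta uu^T&\delta P^T&0\\ \delta P&0&Q^T\\0&Q&0\end{pmatrix}.$$
It is continuous and nondecreasing in $\beta$. The spectra of $B,|B|,B',|B'|$ are symmetric about zero. Diagonalizing $B$ and $|B|$ therefore gives
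$$\|B'\|=\Lambda_\delta(1,Q),\qquad\|\,|B'|\,\|=\Lambda_\delta(r,|Q|).$$
Apply the definition of $\gamma$ to the enlarged diagram, and then let $r\to\gamma$. We obtain
$$\Lambda_\delta(\gamma,|Q|)\le\gamma\,\Lambda_\delta(1,Q).\tag{11}$$

**Expansion at $\delta=0$.** The matrix $Q$ is itself the matrix of a diagram, so $\|\,|Q|\,\|\le\gamma s<\gamma$. Hence, at $\delta=0$, the two largest eigenvalues in (11) are simple. They equal $\gamma$ and $1$, and both have eigenvector $(u,0,0)$. Second-order perturbation of a simple eigenvalue, together with $Q\sigma=0$, gives
$$\Lambda_\delta(1,Q)=1+\delta^2\langle\sigma,(1-Q^TQ)^{-1}\sigma\rangle+o(\delta^2)=1+\delta^2|\sigma|^2+o(\delta^2),$$
$$\Lambda_\delta(\gamma,|Q|)=\gamma+\delta^2\big\langle\sigma,(\gamma-|Q|^T|Q|/\gamma)^{-1}\sigma\big\rangle+o(\delta^2).$$
By Cauchy–Schwarz, the last inner product is at least $|\sigma|^2/(\gamma-\theta/\gamma)$.

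Comparing the coefficients of $\delta^2$ in (11) yields $1/(\gamma-\theta/\gamma)\le\gamma$, that is, $\gamma^2\ge1+\theta$. Letting $s\to1$ and $n\to\infty$ in (10) gives $\gamma^2\ge9/4$.

Together with (2) and §§2–4, this proves Theorem 1. ∎

## 6. Proofs of Theorem 2 and Corollary 3

Let $T$ be a bounded symplectic automorphism of $\mathcal H$. Its polar decomposition is $T=e^AU$, where $U$ preserves $W_+$, and $A$ is self-adjoint and anticommutes with the Hilbert transform. Thus $A$ interchanges $W_+$ and $W_-$ and has symmetric spectrum. The subspace $TW_+$ is the graph of $\tanh A|_{W_+}$, an operator of norm $\tanh\|A\|$. Its distance from the origin of $\mathcal S$ is therefore $\|A\|=\log\|T\|$.

This proves the first identity in (1). Since $d_{\mathcal S}$ is invariant under the symplectic group, it also gives
$$d_{\mathcal S}(\Pi[h_1],\Pi[h_2])=\log\|V_h\|,\qquad h=h_1\circ h_2^{-1}.$$
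Theorem 1 now yields $d_T-\log\gamma\le d_{\mathcal S}\le d_T$, with optimal additive constant.

It remains to prove $d_T\le4d_{\mathcal S}$. If $\kappa\le\frac15$, the classical bound $k\le3\kappa$ and convexity give
$$d_T\le\operatorname{artanh}(3\kappa)\le5\kappa\operatorname{artanh}\tfrac35=5\kappa\log2\le4d_{\mathcal S}.$$
If $\kappa\ge\frac15$, then $\|V_h\|^6\ge\frac{27}8>\frac{10}3$. Theorem 1 then gives $K(h)\le\|V_h\|^8$, which is the required inequality. This proves Theorem 2.

Part 1 of Corollary 3 is a rearrangement of Theorem 1 using (1). For part 2, the holomorphic map $\Pi$ does not increase Carathéodory distance, so $d_{\mathcal S}(\Pi X,\Pi Y)\le d_C(X,Y)\le d_T(X,Y)$. For part 3, apply Theorem 1 to $h^n$, note that $V_{h^n}=V_h^n$, and take $2n$-th roots. ∎
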